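\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\hol}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\Proj}{\mathbf{Proj}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{ex}[teo]{Example}

\begin{document}
\title{Fibrations of genus three with arbitrary fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D06, 14J29, 14H10}

\begin{abstract}
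We study relatively minimal fibrations $f:S\to B$ of genus $3$, with no
assumption on the general fibre or on the singular ones. We obtain:

1) A structure theorem for all such fibrations. It contains the theorems of
Catanese--Pignatelli and of Murakami, which require every fibre to be
$2$-connected.

2) A proof of the Morsification conjecture of Xiao and Reid in genus $3$.

3) An example showing that, without $2$-connectedness, no structure theorem
with unobstructed local data can be functorial.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

To construct or classify surfaces fibred in curves of low genus, one wants
equations which are canonically attached to the fibration and from which the
invariants can be read off. Catanese and Pignatelli \cite{CP} extracted such
equations from the relative canonical algebra. Their description covers every
fibration of genus $2$. In genus $3$ it is the following.

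\medskip
\noindent{\bf Theorem (\cite[Section 7]{CP}).} {\it Relatively minimal
nonhyperelliptic fibrations of genus $3$ whose fibres are all $2$-connected
correspond bijectively, and functorially, to admissible $5$-tuples
$(B,V_1,\tau,\xi,w)$.}
\medskip

Here $V_1$ is a rank $3$ bundle on $B$, $\xi$ is an extension of $\hol_\tau$
by $S^2V_1$, and $w$ is a relative quartic equation. Murakami \cite{Mu} proved
the hyperelliptic counterpart, again for $2$-connected fibres.

This hypothesis excludes the multiple fibres. It also excludes the simplest
reducible stable curve, an elliptic curve meeting a curve of genus $2$ in one
point, and so a divisor of $\overline{\mathcal M}_3$. On the excluded fibres
the canonical system has base points, and the canonical rings, studied by
Mendes Lopes \cite{ML}, are much more complicated.

We remove the hypothesis. We show that every genus $3$ fibration has a unique
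model $Y$ over its orbifold base whose dualizing sheaf is relatively ample and
base point free, and whose singularities are rational double points or
elliptic double points $z^2=x^3+a(u)x+b(u)$. Every fibre of $Y$ is a complete
intersection of type $(2,4)$ in $\PP(1,1,1,2)$. The fibration is then encoded
by:
\begin{itemize}
\item an orbifold curve $\B$ of genus $b$, with $r$ points of order two;
\item a vector bundle $U$ of rank $3$ on $\B$;
\item a map $\sigma:S^2U\to V$ to a bundle of rank $6$, of rank at least $5$
at every point, which defines a threefold $W\to\B$;
\item a finite set $\K$ of weighted blow-ups of smooth points of $W$, with
weights $(1,2k_i,3k_i)$; we put $\kappa=\sum k_i$;
\item a section $w$, up to scalars, of a rank $15$ bundle determined by these
data.
\end{itemize}
Admissibility (Definition \ref{adm}) is an open condition on these data.

\medskip
\noindent{\bf Theorem \ref{main}.} {\it Relatively minimal fibrations
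$f:S\to B$ of genus $3$ correspond bijectively, up to isomorphism, to
admissible $5$-tuples $(\B,U,\sigma,\K,w)$. The invariants are
\begin{align*}
\chi(\hol_S)&=\deg U-\kappa+\tfrac r2+2(b-1),\\
K_S^2&=\deg V-\deg U-\kappa+4r+16(b-1).
\end{align*}}

The fibres are all $2$-connected exactly when $r=\kappa=0$. In that case we
recover \cite{CP} if $\det\sigma\not\equiv0$, and \cite{Mu} if
$\det\sigma\equiv0$. For every nonhyperelliptic fibration we get
(Corollary \ref{index})
\[K_S^2=3\chi(\hol_S)+10(b-1)+h+2\kappa+3r,\]
where $h\ge0$ counts zeros of $\det\sigma$. Reid \cite{R1} expressed the
excess $K_S^2-3\chi(\hol_S)-10(b-1)$ as a sum of local terms, the Horikawa
indices. Ashikaga \cite{As} has recently computed these indices by a different
method, through orbifold modular invariants.

Our main application concerns the Morsification conjecture of Xiao and Reid
(\cite{R1}, see also \cite{AK}, \cite{En}), which asks to deform a fibre germ
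into fibres of the simplest kinds. Call a fibre {\bf Morse} if it is smooth,
or reduced with one node as its only singularity, or twice a smooth curve.
Horikawa \cite{Ho} treated genus $2$, and Arakawa and Ashikaga \cite{AA}
studied hyperelliptic splittings. Takamura \cite{Ta} showed, in genus at most
$5$, that every topological type other than the one-nodal and the multiple
smooth ones contains {\em some} germ which splits. We prove the statement for
{\em every} germ of genus $3$.

\medskip
\noindent{\bf Theorem \ref{morse}.} {\it Every relatively minimal fibre germ
of genus $3$ has a one-parameter deformation whose general member has only
Morse fibres. It can be chosen with exactly $\kappa$ reducible fibres, $r$
double fibres and, if the germ is nonhyperelliptic, $h$ smooth hyperelliptic
fibres.}
\medskip

One part of the theorem of \cite{CP} does not extend. A family of admissible
$5$-tuples gives a flat family of fibrations (Proposition \ref{fam}), but the
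converse fails in general. This cannot be repaired by another choice of
unobstructed data: Proposition \ref{two} gives a germ with two Morsifications
which lie in no common irreducible family.

The idea of replacing the elliptic tails of a stable curve by cusps is due to
Schubert \cite{Sc}, and was developed in \cite{HH} and \cite{HL}. Schwegele,
Stern and Wewers \cite{SSW} use it to obtain a plane model from the stable
model of a quartic with nonhyperelliptic stable reduction. Our model $Y$ is
constructed without stable reduction, so the tails may be nonreduced and only
some of them are to be contracted. The facts on elliptic singularities in
Section 2 go back to Laufer, Reid and Yau (\cite{La}, \cite{R2}, \cite{Ya}).
The study of base points in Section 3 uses the duality method of \cite{CFHR},
and the algebra attached to $\sigma$ is modelled on \cite{CP}.

\section{Generalities on double fibres and elliptic double points}

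We work over $\C$. A {\em fibration} is a relatively minimal fibration
$f:S\to B$ of genus $3$ with $S$ smooth, and $K=K_S$. The base is a projective
curve of genus $b$ or, in local statements, a small disc $\Delta$ with
coordinate $t$ and central fibre $F=f^*(0)$. The words {\em ample} and
{\em generated} are meant relative to the base. RDP stands for rational double
point.

The multiplicity of a fibre divides $g-1=2$. Near a double fibre, the
normalized base change $t=s^2$ is an \'etale double cover of $S$, and is a
fibration without multiple fibres. The {\em orbifold base} $\B$ is the curve
$B$ with a point of order two under each of the $r$ double fibres. Near such a
point, an object over $\B$ is an equivariant object over the $s$-disc, and
local statements refer to this chart. Two conjugate points of a chart are
counted once. Degrees on $\B$ lie in $\frac12\Z$, and
$\deg K_\B=2b-2+\frac r2$.

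\begin{df}
A {\bf tail point of level} $k\ge1$ is an isolated surface singularity
\begin{equation}\label{wei}
z^2=x^3+a(u)x+b(u),\qquad
k=\min\big(\lfloor\tfrac14\ord a\rfloor,\lfloor\tfrac16\ord b\rfloor\big).
\end{equation}
We write $v$ and $\nu$ for the monomial valuations giving $(u,x,z)$ the
weights $(1,2,3)$ and $(1,2k,3k)$. Unless $\nu$ is mentioned, weights and
leading forms refer to $v$. We put $\I_n=\{\nu\ge nk\}$. With $e=u^k$, this
ideal is generated by the monomials $e^ix^jz^l$ with $i+2j+3l\ge n$.
\end{df}

Let $Y'\to Y$ be the weighted blow-up of a tail point with weights $(1,2,3)$.
Its main chart is $z^2=x^3+u^{-4}ax+u^{-6}b$, and the one remaining point of
the exceptional curve $\Gamma$ is smooth on $Y'$. So $\Gamma$ is an integral
Cartier divisor of arithmetic genus $1$, with $\Gamma^2=-1$ and discrepancy
$-1$. If $k>1$, then $Y'$ has a tail point of level $k-1$. If $k=1$, the new
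Weierstrass equation is minimal, and so has at most an RDP \cite[III.3]{Mi}.
The point is {\em simple elliptic} if $\Gamma$ is smooth. The converse
construction is well known.

\begin{lem}\label{contr}
Let $\Gamma$ be a compact integral Cartier divisor on a normal Gorenstein
surface $Y'$, with $p_a(\Gamma)=1$ and $\Gamma^2=-1$. Then $\Gamma$ contracts
to a tail point, the contraction $\rho$ is the weighted blow-up above, and
$R^1\rho_*\hol_{Y'}$ has length $1$.
\end{lem}

\begin{proof}
The contraction exists by Grauert's criterion. For $n\ge1$ we have
$H^1(\hol_\Gamma(-n\Gamma))=0$, hence $R^1\rho_*\hol(-n\Gamma)=0$. So
$R^1\rho_*\hol=H^1(\hol_\Gamma)$, and the filtration by the ideals
$\rho_*\hol(-n\Gamma)$ has graded ring
\[\bigoplus_{n\ge0}H^0(\hol_\Gamma(-n\Gamma))
=\C[u,x,z]/(z^2-x^3-\alpha u^4x-\beta u^6).\]
Lifting generators and relation, we get a hypersurface with this leading form,
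whose weighted blow-up is $Y'$. Weierstrass preparation, first in $z$ and then
in $x$, gives \eqref{wei} and preserves the weights.
\end{proof}

\begin{lem}\label{res}
Let $Y$ be a germ of tail point of level $k$ in a smooth threefold $M$, and
let $\rho:S\to Y$ be its minimal resolution.
\begin{enumerate}
\item The map $\rho$ factors through the $k$ successive weighted blow-ups.
Their exceptional curves pull back to divisors $E_k>\dots>E_1$ with
$E_j^2=-1$ and $KE_j=1$. Setting $\E=\sum E_j$, we have $\rho^*K_Y=K+\E$, and
$R^1\rho_*\hol_S$ has length $k$.
\item The weighted blow-up $\tilde Y$ defined by $\nu$ has only RDPs, and $S$
is its minimal resolution. We have $\rho_*\hol_S(-n\E)=\I_n\hol_Y$, and $\nu$
depends only on $Y\subset M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The curve $\Gamma=\{u=0\}$ pulls back under the next blow-up to its strict
transform plus the new exceptional curve. So the strict transform has
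canonical degree $0$. After $k$ steps we reach a surface with RDPs and nef
canonical class, whose minimal resolution is therefore $S$. The formulas
follow step by step.

(2) The main chart of $\tilde Y$ is the minimal Weierstrass equation in
$u$, $x/u^{2k}$, $z/u^{3k}$. At the remaining point of the exceptional curve
$C$, the equation is $\xi\eta=u^k$, with $\xi=z/x$. The discrepancy of $C$ is
$-k$, so $K_{\tilde Y}$ is ample over $Y$. Hence $S$ is the minimal resolution
of $\tilde Y$, and $kC$ pulls back to $\E$. The $\nu$-leading form of
\eqref{wei} is irreducible, so $\nu$ induces on $\hol_Y$ the filtration by
$\ord_C$. This gives the formula for $\I_n\hol_Y$. It also shows that the
ideals $\{\nu\ge n\}\subset\hol_M$ with $n\le6k$ are intrinsic, and these
determine $\nu$.
\end{proof}

Thus a tail point of level $k$ lowers both $K^2$ and $\chi$ by $k$.

\begin{lem}\label{sec}
Let $\{\phi=0\}\subset M$ be a tail point, and let $\{\ell=0\}$ be a smooth
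surface through it. One of the following holds for the curve $\phi=\ell=0$.
\begin{itemize}
\item[(a)] $v(\ell)=1$, and the curve has an ordinary cusp. On the surface
$\ell=0$ the ideal $\I_6$ restricts to $(\phi)+\m^3$.
\item[(b)] $v(\ell)=2$, and $u,\ell,z$ are coordinates. The function
$\phi|_{\ell=0}$ of $u,z$ has weight $6$ and contains $z^2$.
\item[(c)] $v(\ell)=3$, and $u,x,\ell$ are coordinates. The function
$\phi|_{\ell=0}$ of $u,x$ has weight $6$ and contains $x^3$.
\item[(d)] Up to constants, $\ell$ has leading form $u^2$ and linear part $z$.
The curve has the unibranch singularity $E_6$.
\end{itemize}
The multiplicity is $2$ in cases {\rm(a), (b)} and $3$ in cases
{\rm(c), (d)}. A node never occurs.
\end{lem}

\begin{proof}
Solve $\ell=0$ for the first of $u,x,z$ which occurs in its linear part, and
substitute in \eqref{wei}.
\end{proof}

\section{Contracting the tails}

In this section $f$ has no multiple fibres. By Zariski's lemma, a divisor $D$
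supported on $F$ then has $D^2\le0$, with equality only for $D\in\Z F$.

\begin{df}
A {\bf tail} is a divisor $E$ supported on a fibre, with $E^2=-1$ and $KE=1$.
\end{df}

If $D=D_+-D_-$, where $D_\pm>0$ have no common component, then $D^2\le-2$, and
equality forces $D_\pm^2=-1$. So a tail is effective. It consists of one
component $C$ with $KC=1$, which has multiplicity one and which we call its
{\bf core}, and of $(-2)$-curves.

\begin{lem}\label{tails}
\begin{enumerate}
\item Distinct tails are orthogonal. Tails with distinct cores are disjoint.
\item The tails with a given core form a chain $E_1<\dots<E_n$, and each
$R_i=E_{i+1}-E_i$ is a $(-2)$-curve.
\item $E_1R=0$ for every $(-2)$-curve $R\le E_1$.
\item The multiplicities of the cores in $F$ add up to at most $3$.
\end{enumerate}
\end{lem}

\begin{proof}
For tails $E\ne E'$, neither of $E\pm E'$ lies in $\Z F$, since $KF=4$. So
$-2\pm2EE'<0$, and $EE'=0$. In particular there are finitely many tails. Write
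$E=D_++D$ and $E'=D_-+D$, where $D=\min(E,E')$. If the cores differ, $D_\pm$
are tails with the cores of $E$ and $E'$. Then $D^2=(E-D_+)(E'-D_-)=0$, so
$D=0$, and (1) follows. If the cores agree, $D_\pm$ are sums of $(-2)$-curves
and have even squares. So one of them is zero, and $E,E'$ are comparable.

The reflection in a $(-2)$-curve $R$ permutes the tails. By (1), this gives
$ER\in\{0,\pm1\}$, and $E+(ER)R$ is a tail. As $E_iR_i=1$, some component $R$
of $R_i$ has $E_iR=1$. Then $E_i+R=E_{i+1}$, proving (2).

Likewise $E_1R\ge0$ for every $(-2)$-curve $R$. If (3) failed, then
$E_1C\le-2$. Since $C^2\ge-3$, we would get $(E_1-C)^2\ge0$, and so $E_1=C$,
which is absurd.

Finally, let $N$ be the sum of $K$ and of all the tails in $F$. It is fixed by
the reflections, so it is orthogonal to the $(-2)$-curves. It is orthogonal to
the tails, hence to the cores. As $NF=4$, some component of $F$ is neither a
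core nor a $(-2)$-curve. This component contributes to $KF=4$, whence (4).
\end{proof}

\begin{teo}\label{model}
There is a unique birational morphism $\rho:S\to Y$ over $B$ such that $Y$ is
normal, has only RDPs and tail points, and $\omega_{Y|B}$ is ample and
generated.
\end{teo}

We call $\pi:Y\to B$ the {\bf cuspidal model} of $f$.

\begin{proof}
The question is local on $B$. Suppose that some curves of $F$ contract to a
tail point of level $k$. The divisors of Lemma \ref{res} are then the first
$k$ tails of a chain. Indeed, a tail $E\le E_k$ is contracted, so
$(K+\E)E=0$, and $E$ is one of the $E_j$ by orthogonality.

For each chain, let $k$ be the largest integer such that $E_1,\dots,E_k$ come
from a tail point in this way. We have $k\ge1$: by Lemma \ref{tails}(3), $E_1$
descends to an integral Cartier divisor when its $(-2)$-curves are contracted,
and Lemma \ref{contr} applies. Note that
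\begin{equation}\label{bp}
\text{for $j\le k$, the sheaves $\hol(-E_j)$ and
$\hol\big(K+\textstyle\sum_{i<j}E_i\big)$ are not generated near $E_j$.}
\end{equation}
In fact both are pulled back from line bundles of degree one on the genus one
curve $\Gamma$ which corresponds to $E_j$.

{\em Uniqueness.} By \eqref{bp}, a model with generated dualizing sheaf has a
tail point of the maximal level $k$ for each chain. So $\rho^*K_Y=K+\E$, where
$\E$ is now the sum of $E_1+\dots+E_k$ over all the chains. By ampleness this
determines $Y$.

{\em Existence.} Let $\pi_0:Y_0\to\Delta$ be obtained by contracting only the
support of $\E$, and let $G$ be its central fibre. The other curves orthogonal
to the nef divisor $K+\E$ are $(-2)$-curves disjoint from $\E$, and they
contract to RDPs. So it suffices to show that $K+\E$ is generated.

The sheaf $R^1f_*\omega_S$ is torsion free. Hence $f_*\hol(K+\E)$ maps onto
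the sections of $\hol_\E(K+\E)\cong\hol_\E$, and there are no base points on
$\E$. Suppose that $p\in F\setminus\E$ is a base point.

The sheaf $R^1\pi_{0*}\hol\subset R^1f_*\hol_S$ is torsion free, so
$h^0(\hol_G)=1$, and all sections of $\omega_G$ extend to $Y_0$. Thus
$h^1(\m_p\omega_G)=2$. By duality there is a map $\psi:\m_p\to\hol_G$ which
does not extend across $p$. We pull it back to a map $\m_p\to\hol_F$.

The function $\psi$ is constant on some reduced component of $F$. This is
clear if a component misses $p$. If $p$ is singular on $F$, then $\psi$ lies
in the finite dimensional algebra $\Hom(\m_p,\m_p)$, and it is clear again.
Otherwise $F$ is integral and $\psi$ has one simple pole, which is impossible
in genus $3$. We subtract this constant from $\psi$.

Let $A'\le F$ be the largest divisor on which $\psi$ vanishes, and let
$A=F-A'$. Both are nonzero. The map $\psi$ induces an injection
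$\m_p\hol_A\to\hol_A(-A')$ with finite cokernel. Comparing Euler
characteristics and using $AA'\ge1$, we find that $AA'=1$, that $p\in A$, and
that the injection is an isomorphism. So $A^2=A'^2=-1$. The numbers $KA$ and
$KA'$ are odd with sum $4$, so one of $A,A'$ is a tail. Say it is $E_j$, in a
chain with associated integer $k$.

Near each singular point of $Y_0$, the function $\psi$ lifts from $G$ to
$Y_0$. The lift and $t$ generate the ideal of $A'$. Therefore $\hol(-A')$ is
generated near $\E$. If $j\le k$, then $E_j\ne A$, since $p\notin\E$, and
$E_j=A'$ contradicts \eqref{bp}. So $j>k$. Now $\hol(-A')$ is generated near
$E_k$ and has degree $0$ on $E_k$. Hence it is trivial near $E_k$, and so is
$\hol(E_j)$.

As $E_jR_{j-1}=-1$, the curve $R_{j-1}$ is not a component of $E_k$. If
$j>k+1$, it is orthogonal to $E_k$, hence disjoint from it, and
$\hol(E_{j-1})$ is also trivial near $E_k$. So we may take $j=k+1$. Then
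$E_{k+1}$ descends to a Cartier divisor $\Gamma$ on $Y_0$, namely the reduced
image of $R_k$. It has $\Gamma^2=-1$ and $K_{Y_0}\Gamma=1$. By Lemma
\ref{contr} it contracts to a tail point, which contradicts the maximality of
$k$.
\end{proof}

For a fibration with double fibres we apply the theorem in the charts of $\B$.
By uniqueness the involution of a chart acts on $Y$. This action is free.
Indeed, a free involution of $S$ preserves neither a core, which has odd
canonical degree, nor a tree of rational curves, which has $\chi(\hol)=1$. So
every fibration has a cuspidal model $\pi:Y\to\B$.

\section{Genus 3 fibrations: the structure theorem}

For $2$-connected fibres the next lemma is contained in \cite{ML}.

\begin{lem}\label{ring}
The canonical ring of a fibre $G$ of the cuspidal model is a complete
intersection $\C[x_1,x_2,x_3,y]/(q,w)$, with $\deg x_i=1$,
$\deg y=\deg q=2$ and $\deg w=4$.
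\end{lem}

\begin{proof}
As in the proof of Theorem \ref{model}, $h^0(\hol_G)=1$. Two general sections
$x_1,x_2$ of $\omega_G$ give a finite flat map to $\PP^1$. So the canonical
ring $R$ is free over $\C[x_1,x_2]$, and it is Gorenstein by Serre duality. By
Riemann--Roch, $R/(x_1,x_2)$ has Hilbert function $1,1,1,1$. Being Gorenstein,
it has a basis $1,x_3,y,x_3y$. Thus it equals $\C[x_3,y]/(x_3^2-\mu y,y^2)$
for some $\mu\in\C$. These generators and relations lift to $R$.
\end{proof}

Put $U=\pi_*\omega_{Y|\B}$ and $V=\pi_*\omega_{Y|\B}^2$. These bundles commute
with base change, so the multiplication $\sigma:S^2U\to V$ has rank at least
$5$ everywhere. For any such map between bundles on an orbifold curve, define
\[\A=\Sym(U\oplus V)/(xx'-\sigma(xx')),\quad W=\Proj\,\A,\quad
L=\det V\otimes(\det U)^{-3},\]
where $U$ has degree $1$, $V$ has degree $2$, and $x,x'$ run through $U$.
Locally five generators of $V$ can be eliminated, and
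\begin{equation}\label{loc}
\A=\hol[x_1,x_2,x_3,y]/(q),\qquad q=Q(x,t)-\mu(t)y.
\end{equation}
Here $q$ is nonzero on each fibre, and $\mu$ is $\det\sigma$ up to a unit. In
particular $\A_4$ is locally free of rank $15$.

\begin{lem}\label{adj}
Let $L'\subset\A_4$ be a line subbundle. Suppose that the fibres of the
divisor $Y\subset W$ which it defines are curves, on which the sections of $U$
have no common zero. Then
\[\omega_{Y|\B}\cong\hol_Y(1)\otimes\pi^*(L\otimes L'^{-1}),\qquad
\pi_*\hol_Y(n)=(\A/L'\A)_n.\]
\end{lem}

\begin{proof}
The surface $Y$ lies in the smooth part of the weighted projective bundle
$\Proj\,\Sym(U\oplus V)$, whose relative canonical sheaf is
$\hol(-15)\otimes\det U\otimes\det V$. It is the zero scheme of a regular
section of $(S^2U)^\vee(2)\oplus L'^{-1}(4)$. Adjunction and
$\det S^2U=(\det U)^4$ give the first formula. The second holds because the
fibres are complete intersections.
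\end{proof}

By Lemma \ref{ring} the cuspidal model is such a divisor, and by Lemma
\ref{adj} its equation is a map $w:L\to\A_4$. The next lemma allows us to
impose the tail points by linear conditions on $w$.

\begin{lem}\label{smooth}
The threefold $W$ is smooth at each tail point $P$ of the cuspidal model.
\end{lem}

\begin{proof}
Suppose not. In the chart $x_3=1$, choose the coordinates $x_1,x_2,y,t$ to
vanish at $P$. Then $\mu(0)=0$ and $q=Q+tq'$, where $q'(P)=0$ and $Q$ is
$x_1x_2$ or $x_1^2$. Since $Y$ has embedding dimension $3$, the threefold
$M=\{w=0\}$ is smooth at $P$. We apply Lemma \ref{sec} in $M$, with $\phi=q$.
The form $w$ contains $y^2$, so $(x_1,x_2,t)$ has colength at most $2$ in
$\hol_{M,P}$. In particular $dx_1,dx_2$ are independent if $t\in\m^2$.

{\em Case $Q=x_1x_2$.} If $t\in\m^2$, the quadratic part of $q$ has rank $2$,
which is false for a tail point. Otherwise the section $t=0$ is the reducible
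curve $x_1x_2=0$, so it is of type (b) or (c). The two factors have weights
$3,3$ in case (b), and $2,4$ in case (c). Their intersection number is then at
least $9/3$, respectively $8/2$. This contradicts the bound on the colength.

{\em Case $Q=x_1^2$.} We claim that on $M$ one can write
\[q=c^2+tg,\qquad v(c)=3,\qquad (c,t,g)=(x_1,t,q').\]
If $t\notin\m^2$, the section $t=0$ is given by a square, so it is of type
(b). Then $x_1$ is congruent modulo $t$ to a function $c$ of weight $3$, and
the claim follows. If $t\in\m^2$, the linear part of $x_1$ is a multiple of
$z$. The section $x_1=0$ is given by the product $tq'$, so it is of type (c),
and we take $c=x_1$.

Now $tg$ has weight $6$ and contains $x^3$. Hence $\{v(t),v(g)\}=\{2,4\}$. By
the weighted B\'ezout inequality, $(c,t,g)$ has colength at least
$3\cdot2\cdot4/6=4$, with equality only if the three leading forms have no
common nontrivial zero. On the other hand, the scheme $x_1=t=q'=w=0$ is
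supported in the singular locus of $Y$. So it is finite, and it has length
$4$, being of type $(2,4)$ in $\PP(1,1,2)$. Therefore it is concentrated at
$P$, and equality holds.

It follows that, on the weighted blow-up $Y'$, the function $t$ is everywhere
locally a unit times a square. Away from $\Gamma$, use $t=-x_1^2/q'$. Along
$\Gamma$, divide $t$ and $g$ by the even powers $v(t)$ and $v(g)$ of an
equation of $\Gamma$. One of the two quotients is a unit, and $tg=-c^2$. So
$F$ is a double fibre, which is excluded over $\B$.
\end{proof}

\begin{df}\label{tuple}
A {\bf genus three $5$-tuple} $(\B,U,\sigma,\K,w)$ consists of:
\begin{itemize}
\item a projective orbifold curve $\B$, whose orbifold points have order two;
\item a rank $3$ bundle $U$ on $\B$;
\item a map $\sigma:S^2U\to V$ to a rank $6$ bundle, everywhere of rank
$\ge5$;
\item a {\bf marking} $\K$: finitely many smooth points $P_i$ of $W$, each
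with a valuation $\nu_i$ which is monomial with weights $(1,2k_i,3k_i)$ in
some local coordinates $(u,x,z)$;
\item a point $w\in\PP\big(H^0(\B,\A_4^\K\otimes L^{-1})\big)$.
\end{itemize}
Here $\I_n\subset\hol_W$ is the ideal given by $\nu_i\ge nk_i$ for all $i$,
and $\A_4^\K\subset\A_4$ is the subsheaf, of finite colength, of the forms
lying in $\I_6$. We put $\kappa=\sum k_i$ and $Y=\{w=0\}$. We denote by
$\tilde Y$ the strict transform of $Y$ in $\Proj\bigoplus\I_n$.
\end{df}

By Lemmas \ref{smooth} and \ref{res}(2), the tail points of the cuspidal model
define a marking. So every fibration has an {\bf associated $5$-tuple}.

\begin{df}\label{adm}
A $5$-tuple is {\bf admissible} if:
\begin{itemize}
\item[(i)] the fibres of $Y$ are curves on which the sections of $U$ have no
common zero, and the involutions of the charts act freely on $Y$;
\item[(ii)] at each marked point, $w$ contains $z^2$ and $x^3$;
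\item[(iii)] $\tilde Y$ has at most RDPs;
\item[(iv)] for each irreducible curve $D$ in a fibre of $Y$, the ideal $\I_6$
has colength at most $6\deg\hol_D(1)$ on the normalization of $D$;
\item[(v)] no fibre of $\tilde Y\to\B$ is twice a Cartier divisor.
\end{itemize}
\end{df}

\begin{oss}
Conditions (iv) and (v) only concern the fibres through marked points. For
(v), note that the canonical system of a double fibre $2F'$ has base points.
Indeed $\hol_{F'}(F')$ is a nontrivial torsion bundle \cite[III.8.3]{BHPV}, so
$\hol_{F'}(K)$ has degree $2$ and only one section.
\end{oss}

\begin{teo}\label{main}
The $5$-tuple associated to a relatively minimal fibration of genus $3$ is
admissible. Conversely, for an admissible $5$-tuple, the minimal resolution
$S$ of $\tilde Y$ is such a fibration. These constructions are mutually
inverse on isomorphism classes. The relative canonical algebra of $S$ over
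$\B$ is the subalgebra
$\bigoplus_n\pi_*(\I_n\hol_Y(n))$ of $\A/(w)$, and
\begin{align*}
\chi(\hol_S)&=\deg U-\kappa+\tfrac r2+2(b-1),\\
K_S^2&=\deg V-\deg U-\kappa+4r+16(b-1).
\end{align*}
\end{teo}

\begin{proof}
The associated $5$-tuple of a fibration satisfies (i)--(iii), by Section 3 and
Lemma \ref{res}.

Take any $5$-tuple satisfying (i)--(iii). By Lemma \ref{adj}, $Y$ is a family
of connected curves of genus $3$ with $\omega_{Y|\B}=\hol_Y(1)$. By (ii) and
Weierstrass preparation, $Y$ has an equation \eqref{wei} at $P_i$, in
coordinates in which $\nu_i$ is still monomial, with $\ord a\ge4k_i$ and
$\ord b\ge6k_i$. By (iii), $P_i$ is a tail point of level exactly $k_i$, and
the other singularities of $Y$ are RDPs. Since the involutions act freely, the
minimal resolutions in the charts descend to a smooth surface $S$, with double
fibres over the orbifold points.

By Lemma \ref{res}, $\omega_{S|\B}=\rho^*\hol_Y(1)\otimes\hol(-\E)$, and
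$\I_6$ generates $\hol_S(-6\E)$. So (iv) says that $K$ is nonnegative on the
strict transform of each $D$, that is, that $S$ is relatively minimal. Half of
a double fibre of $S$ is orthogonal to all $(-2)$-curves, and so descends to a
Cartier divisor on $\tilde Y$. Hence (v) says that $\B$ is the orbifold base.

This shows that associated $5$-tuples are admissible, and that they give back
the fibration. For an admissible $5$-tuple, $Y$ is the cuspidal model of $S$,
by the uniqueness in Theorem \ref{model}. Lemma \ref{adj} then recovers $U$,
$\sigma$ and $w$, and Lemma \ref{res}(2) recovers $\K$. The latter also gives
the relative canonical algebra.

Riemann--Roch gives $K_{Y|\B}^2=\deg V-\deg U$, as one checks after pulling
back to an ordinary curve covering $\B$. Hence
\[K_S^2=K_{Y|\B}^2-\kappa+8\deg K_\B,\]
which is the second formula. Over an orbifold point the quotient of the fibre
$G$ has $\chi(\hol)=-1$. So the involution has eigenvalues $1,1,-1$ on
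$H^1(\hol_G)$, the fibre of $U^\vee$. The first direct image of $\hol_Y$ on
$B$ is the invariant part of $U^\vee$, and so has degree $-\deg U-\frac r2$.
The Leray spectral sequence gives $\chi(\hol_Y)=\deg U+\frac r2+2(b-1)$, and
$\chi(\hol_S)=\chi(\hol_Y)-\kappa$.
\end{proof}

A fibre is $2$-connected if and only if it is not double and has no tail. So
$r=\kappa=0$ characterizes the fibrations with $2$-connected fibres, and for
these $Y$ is the relative canonical model. If moreover
$\det\sigma\not\equiv0$, the cokernel of $\sigma$ is the sheaf $\hol_\tau$ of
\cite{CP}.

\begin{cor}\label{index}
The general fibre is nonhyperelliptic if and only if
$\det\sigma\not\equiv0$. In this case write $h_p$ for the order of
$\det\sigma$ at an ordinary point $p$. At an orbifold point the order in the
chart is odd, and we write it as $2h_p+1$. With $h=\sum h_p$,
\[K_S^2=3\chi(\hol_S)+10(b-1)+h+2\kappa+3r.\]
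\end{cor}

\begin{proof}
The first assertion follows from \eqref{loc}. At an orbifold point, the
invariant parts of the fibres of $S^2U$ and $V$ have dimensions $4$ and $3$,
the latter by Riemann--Roch on the quotient of $G$. So $\sigma$ has an
invariant kernel and an anti-invariant cokernel there. We can thus choose
$x_1,x_2,q,w$ invariant and $x_3,y$ anti-invariant, and then $\mu$ is an odd
function of $s$. Hence $\deg V-4\deg U=h+\frac r2$, and Theorem \ref{main}
gives the formula.
\end{proof}

\begin{ex}
Let $c$ be a general conic, and let $Y\subset\PP^2\times\Delta$ be given by
$x_1^2c=t(x_2^4+t^2x_3^4)$. Its only singular point is a simple elliptic tail
point. The fibre of $S$ is $2E+2R+D$, where $E$ is the exceptional curve and
the $(-2)$-curve $R$ is the line $x_1=0$. There are two tails, $E$ and $E+R$,
but $\kappa=1$.
\end{ex}

In a {\bf family of $5$-tuples} over a reduced base, the data
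$\B,U,\sigma,w$ vary holomorphically. Near a marked point, we require $\I_n$
to be generated by the $e^ix^jz^l$ with $i+2j+3l\ge n$, where $u,x,z$ are
relative coordinates and $e(u)$ is a monic polynomial deforming $u^k$. So
marked points may split, while $\kappa$ is constant.

\begin{prop}\label{fam}
Admissibility is open in families of $5$-tuples, and the surfaces $\tilde Y$
of an admissible family form a flat family.
\end{prop}

\begin{proof}
Conditions (i) and (ii) are open. The threefolds $\Proj\bigoplus\I_n$ form a
flat family. Under (ii), $\tilde Y$ is the Cartier divisor defined in them by
$w\in\I_6$. This gives flatness, and the openness of (iii). Condition (iv)
says that a high power of $\omega_{\tilde Y}$ is generated and has no higher
cohomology on the fibres, which is open. Finally, RDPs admit a simultaneous
resolution after a finite base change \cite{Ar}. So a neighbourhood of a fibre
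$F$ of $S$ is diffeomorphic to its deformations. If $F$ is not double, the
fibre class is primitive in the second homology of this neighbourhood. Hence
(v) is open.
\end{proof}

For $2$-connected fibres, a family of fibrations conversely gives a family of
$5$-tuples, by base change, as in \cite{CP}. For the general case see
Section 6.

\section{The Morsification conjecture in genus 3}

The proofs of Section 4 are local on the base, apart from the computation of
the invariants. So a germ has a cuspidal model and numbers $\kappa$, $r$ and,
if it is nonhyperelliptic, $h$.

\begin{teo}\label{morse}
Let $f:S\to\Delta$ be a relatively minimal fibre germ of genus $3$. After
shrinking $\Delta$, there is a holomorphic family of fibrations
$f_\epsilon:S_\epsilon\to\Delta$ with $f_0=f$, such that for $\epsilon\ne0$
all the fibres of $f_\epsilon$ are Morse. Exactly $\kappa$ of them are
reducible and $r$ are double. If $f$ is nonhyperelliptic, exactly $h$ are
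smooth hyperelliptic.
\end{teo}

Let $H$ be the vector space of pairs of forms of degrees $(2,4)$ on
$\PP=\PP(1,1,1,2)$. The cuspidal model is given by a map
$\gamma=(q,w):\Delta\to H$. Let $G$ be its central fibre. When $\mu(0)=0$ we
complete the square, so that $w\equiv y^2-g(x)$ modulo $t$.

We use the following standard fact \cite[II.1]{GLS}. A deformation of finitely
many isolated hypersurface singularities over a smooth base is versal as soon
as its Kodaira--Spencer map to the sum of the spaces $T^1$ is onto.

\begin{lem}\label{vers}
\begin{enumerate}
\item The map $H\to H^0(T^1_G)$ is onto.
\item If $G$ contains a tail point and $q(0)$ is not a square, then
$H[t]\to\bigoplus_{P\in G}T^1_{Y,P}$ is onto.
\item Suppose that the quartic forms span $\hol_W/(\I_6,t)$. Then, for every
small deformation of $q$ and of the marking, $w$ can be deformed so as to stay
in $\I_6$.
\end{enumerate}
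\end{lem}

\begin{proof}
(1) The space $H$ maps onto the sections of the normal bundle
$\hol_G(2)\oplus\hol_G(4)$. The sheaf $T^1_G$ is the quotient of this bundle
by the image of $T_\PP|_G$, so it is enough to see that $H^1(T_\PP|_G)=0$.
This follows from the Euler sequence, since $H^1(\hol_G(2))=0$ and
$H^1(\hol_G)\to H^1(\hol_G(1))^3$ is bijective by duality.

(2) We have $T^1_Y/tT^1_Y=T^1_G/\hol_G\theta$, where $\theta$ is the class of
$\gamma'(0)$. By (1) and Nakayama's lemma, it suffices to show that
$H^1(\hol_G\theta)=0$. The surface $q(0)=0$ is smooth at the generic points of
$G$. Hence $\hol_G\theta$, modulo a subsheaf with finite support, is a
quotient of $\hol_D$, where $D=G-G_{\rm red}$.

We claim that $D$ is a plane curve of degree at most $2$, so that
$H^1(\hol_D)=0$. If $\mu(0)\ne0$, then $G$ is a plane quartic, and it is not a
fourfold line by Lemma \ref{sec}. If $\mu(0)=0$, then $D$ is part of the
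reduced conic $y=q(0)=0$.

(3) By Nakayama's lemma, the quartic forms whose coefficients are polynomials
in $t$ of some bounded degree map onto $\hol_W/\I_6$. This space has constant
dimension $16\kappa$ in the deformation. So the map stays onto, and its
kernels form a vector bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morse}]
Assume first that $F$ is not double. We shrink $\Delta$ so that $\gamma$ is
defined near its closure and $F$ is the only singular fibre. In the
nonhyperelliptic case we also arrange that $\mu$ has no zero other than $0$.

\smallskip
{\em The parameter space.} Consider the maps $\gamma+\lambda$, where $\lambda$
is a small polynomial of degree at most a fixed large number. By Weierstrass
preparation, near a tail point of level $k$ the deformed surface is
$z^2=x^3+a(u,\lambda)x+b(u,\lambda)$. Its singularities are RDPs and tail
points. Counting the zeros of $a$ or of $b$, we see that their levels add up
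to at most $k$. Equality holds if and only if $e^4\mid a$ and $e^6\mid b$ for
a monic polynomial $e$ near $u^k$.

Let $Z$ be the reduced analytic set of the $\lambda$, together with such a
polynomial $e$ for each tail point. By Proposition \ref{fam}, $Z$ parametrizes
cuspidal models, and the surfaces $\tilde Y$ form a flat family. Call a point
of $Z$ {\em good} if $\tilde Y$ is smooth with Morse fibres. If $f$ is
nonhyperelliptic, we ask in addition that $\mu$ have simple zeros, lying under
smooth fibres. The points which are not good form a closed analytic subset. It
suffices to show that good points accumulate at the origin. Indeed, we can
then choose a curve through the origin whose other points are good, and resolve
$\tilde Y$ simultaneously after a base change. The three counts follow, since
a reducible Morse fibre has exactly one tail.

\smallskip
{\em Moves.} We reach a good point by finitely many arbitrarily small moves in
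$Z$, always calling $\gamma$ the current map. Suppose that $\gamma_\epsilon$
deforms $\gamma$ near one value $t_0$, and keeps the sum of the levels. Extend
it by $\gamma$ near the other values under tail points. Put
$\Phi=\prod(t-t_i)^{7k_i}$, where the product runs over all the resulting tail
points, lying over $t_i$ and of level $k_i$. Then $\gamma_\epsilon-\gamma$ is
congruent modulo $\Phi$ to a polynomial of degree less than $7\kappa$, which
tends to $0$ with $\epsilon$ by Cauchy's formula. Adding it to $\gamma$ gives
a nearby point of $Z$. This point has the same fibres over the $t_i$ as
$\gamma_\epsilon$, the same singular points on them, and the same
$\nu$-leading forms at the tail points.

So we may treat the fibres through tail points one at a time, by local
deformations. We write $G$ for the fibre at hand, and assume that it lies over
$t=0$.

\smallskip
{\em Step 1: we may assume that $q(0)$ is not a square.} Let $q(0)=x_1^2$, and
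let $P$ be a tail point. By Lemma \ref{smooth}, $x_1$ is a coordinate on $W$
at $P$, and $(t)=(x_1^2)$ there. Write $g=g_0(x_2,x_3)+x_1g_1$. The section
$x_1=0$ of $Y$ is the curve $y^2=g_0$, so it is of type (a) or (b).

In case (b), $g_0$ vanishes to order at least $6$, so $g_0=0$. Along the line
$D=\{t=x_1=y=0\}$ we then have $dw=-g_1\,dx_1$ near $P$. As $x_1$ is a
coordinate of weight $2$, the cubic $g_1|_D$ vanishes at $P$ to order at least
$4$. So it is zero, and $Y$ is singular along $D$, which is absurd.

Hence $y^2=g_0$ has an ordinary cusp at $P$. It has no other singular point,
so $P$ is the only tail point on $G$. Put $P$ at $x_2=0$, $x_3=1$. Then
$\hol_W/(\I_6,x_1)$ has the basis $1,x_2,x_2^2,y,yx_2$, and is spanned by
cubic forms. So the quartic forms span $\hol_W/(\I_6,x_1^2)$. By Lemma
\ref{vers}(3) we can replace $q$ by $q+\epsilon y$, keeping a marking of the
same level at $P$.

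\smallskip
{\em Step 2: we may assume that the singularities of $Y$ on $G$ are simple
elliptic.} By Lemma \ref{vers}(2), the singular points can be deformed
independently. We smooth the RDPs. We deform a tail point of level $k$ to
\[z^2=x^3+e^4(u^{-4k}a+\alpha)x+e^6(u^{-6k}b+\beta),\]
where $e$ has $k$ distinct roots and $\alpha,\beta$ are general. The
conclusion of Step 1 is an open condition, and persists.

\smallskip
{\em Step 3: we may assume that $G$ is reduced.} A multiple component $D$ of
$G$ is a line or a smooth conic. Let $\delta$ be its degree, and let $\Sigma$
be the component of the fibre $W_0$ of $W$ which contains it. Both $W$ and
$\Sigma$ are smooth along $D$, and $w|_\Sigma$ vanishes doubly on $D$. So
$dw|_D$ is a section of $\hol_D(4)\otimes\hol(-\Sigma)$. This bundle has
degree $4\delta$ if $\Sigma=W_0$, and larger degree otherwise. The section
vanishes only at the tail points on $D$. There are at most $\delta$ of these,
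by (iv).

At such a point $u$ is a parameter on the smooth curve $D$, and
$x=\alpha u^2+\cdots$, $z=\beta u^3+\cdots$ on $D$. The derivative
$\partial w/\partial u$ has order at least $5$ on $D$. If $\beta\ne0$, then
$\partial w/\partial z$ has order $3$. If $\beta=0$, it has order at least
$4$, and $\partial w/\partial x$ has order exactly $4$, because $\Gamma$ is
smooth. Counting zeros, we conclude that $\Sigma=W_0$, that $D$ carries
$\delta$ tail points, and that $\beta=0$ at each of them. Now $dt$ is nonzero
and proportional to $dw$ along $D$, so the section $t=0$ is of type (b) at
these points. Thus $G=2D$ near them, and their exceptional curves have
multiplicity $2$ in $F$.

Since $F$ is not double, $G$ must have a reduced component. So $W_0$ is a
plane and $G=\{x_1^2c=0\}$, where $c$ is a reduced conic which misses the tail
point $P=(0:0:1)$ of $D$. There is no other tail point, since a node does not
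occur in Lemma \ref{sec}. Modulo $t$, the function $x_1$ has weight $3$. So
$x_1-\eta t$ has weight $3$ for some constant $\eta$. We replace $w$ by
\[w+\epsilon(x_1-\eta tx_3)x_2^3.\]
This keeps a simple elliptic point at $P$. The new fibre is
$x_1(x_1c+\epsilon x_2^3)=0$. The cubic factor meets $x_1=0$ only at $P$,
where it is smooth. So it is integral, and the fibre is reduced.

\smallskip
{\em Step 4: we may assume that $G$ is a plane quartic whose only singularity
is one cusp.} By Lemma \ref{vers}(1), $H$ is versal for the singularities of
the reduced curve $G$. So any deformations of the functions $t$ on the germs
$(Y,p)$, for $p\in\operatorname{Sing}G$, are realized together by a
deformation of $\gamma$. At each $p$ we add to $t$ a small general linear form
and a small general constant. The tail points then lie on distinct fibres,
which have ordinary cusps there by Lemma \ref{sec}. These fibres are smooth
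elsewhere, by Bertini's theorem and the choice of the constants.

If $\mu$ vanishes under such a fibre, the fibre is a double cover of a smooth
conic. With a parameter $\xi$ on the conic, $\hol_W/(\I_6,t)$ has the basis
$1,\xi,\xi^2,y,y\xi$. By Lemma \ref{vers}(3) we can again replace $q$ by
$q+\epsilon y$. The fibre of $\tilde Y$ is now a smooth elliptic curve and a
smooth curve of genus $2$, meeting transversally at one point.

\smallskip
{\em Step 5.} We add $\Phi\cdot c$ to $\gamma$, for a small general $c\in H$.
Where $\Phi\ne0$, Sard's theorem makes the new map transverse to the
discriminant hypersurface of $H$ and to $\{\mu=0\}$. It also misses any given
subvariety of codimension two. The general curve with $\mu=0$ is smooth, and
the general singular plane quartic has one node. So we have reached a good
point.

\smallskip
{\em Double fibres.} We work over the $s$-disc, with the coordinates from the
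proof of Corollary \ref{index}, and allow only equivariant perturbations. The
tail points come in conjugate pairs. By Lemma \ref{tails}(4) there is at most
one pair, and the cores have multiplicity one. If there is a pair, $G$ has
therefore ordinary cusps at its two points. As $\mu(0)=0$, the curve $G$ is
the double cover $y^2=g$ of a conic. This conic is reduced, and the cusps lie
over two of its smooth points, which are triple zeros of $g$. If the conic is
reducible, they lie on different lines.

On the conic, quartics can be prescribed to second order at these two points,
and quadrics to first order. So Lemma \ref{vers}(3) applies. We move the two
markings equivariantly off $s=0$, and average the resulting $w$. Steps 1--4
are then carried out on conjugate fibres simultaneously. The polynomial $\Phi$
is even, and the interpolation is equivariant. In Step 5 we add
$\Phi\cdot(c^++sc^-)$, with $c^\pm$ general in the two eigenspaces of $H$. The
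general invariant pair defines a smooth curve, by Bertini's theorem. So the
central fibre becomes smooth, and $\mu$ has a simple zero at $s=0$. The
quotient by the free involution is the required family.
\end{proof}

\section{A germ with two different Morsifications}

\begin{prop}\label{two}
There is a genus $3$ germ with $\kappa=1$ which has two deformations to
fibrations with Morse fibres, the first with one reducible fibre and the second
with none.
\end{prop}

\begin{proof}
Let $N$ be a line bundle of degree $1$ on an elliptic curve $E$, with nonzero
section $\alpha$. Let $\beta\in H^0(N^2)$ have distinct zeros $p_1,p_2$. Then
$\alpha(p_i)\ne0$. In the total space of $N$, the equation
\[z^2=t\beta+\epsilon^2\alpha^2\]
defines curves of genus $2$. For $\epsilon\ne0$ they have at most one node.
The only reducible one is at $t=0$, with components
$E^\pm=\{z=\pm\epsilon\alpha\}$.

The total space has two ordinary double points
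$(z-\epsilon\alpha)(z+\epsilon\alpha)=t\beta$, over $p_1$ and $p_2$. Any
choice of small resolutions gives, for $\epsilon=0$, the same smooth surface,
with central fibre $2E+A_1+A_2$. The choice at $p_i$ decides whether the
exceptional curve $A_i$ belongs to the limit of $E^+$ or to that of $E^-$.

Choose a coordinate $\zeta_i$ along the fibres at a point of $A_i\setminus E$,
the same for all the resolutions when $\epsilon=0$. For a small $\delta$,
remove the discs $|\zeta_i|\le\delta/2$ from all the fibres, and glue the
annuli $\delta/2<|\zeta_i|<2\delta$ by $\zeta_1\zeta_2=\delta^2$. We obtain
deformations of one genus $3$ germ. Its fibre is $2E+D$, where $D$ is a smooth
rational curve with $D^2=-4$. The only tail is $E$, so $\kappa=1$.

For $\epsilon\ne0$ all the fibres are Morse, and those over $t\ne0$ are
irreducible. The fibre over $t=0$ stays reducible if the two discs lie on the
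same curve $E^\pm$, and becomes irreducible otherwise.
\end{proof}

\begin{oss}
The second deformation changes $\kappa$, so it does not come from a family of
$5$-tuples. Moreover, the two deformations are not induced from one family
with irreducible base. Indeed, the members with Morse fibres would form a
connected open set, on which the number of reducible fibres is constant. So no
description of all genus $3$ germs by data with unobstructed deformations can
be functorial in the sense of \cite{CP}.
\end{oss}

\end{document}
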